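\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{{\bf Analytic isometric embeddings near the Janet dimension ---
inversion, approximation, and existence}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Dsc}{{\cal D}}
\newcommand{\Esc}{{\cal E}}
\newcommand{\Nsc}{{\cal N}}
\newcommand{\Osc}{{\cal O}}
\newcommand{\Rsc}{{\cal R}}
\newcommand{\II}{{\rm II}}
\newcommand{\ii}{{\rm i}}
\newcommand{\gk}{\mathfrak{g}}
\newcommand{\pk}{\mathfrak{p}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\begin{document}
\maketitle

\section{Introduction}

Our aim is to determine, up to an additive absolute constant, the dimension
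needed in the real analytic version of Nash's isometric embedding theorem.

Let $V$ be a closed manifold of dimension $n\ge2$ and put $s:=n(n+1)/2$.
By Janet \cite{Janet} and Cartan \cite{Cartan}, an analytic metric on $V$ is
locally induced by analytic maps to $\R^s$, and a generic metric needs at
least $s$ dimensions (cf.\ \cite{GR}). Global analytic isometric embeddings
were obtained by Nash \cite{Nash56,Nash66} and by Greene and Jacobowitz
\cite{GJ}. Gromov \cite{PDR} lowered the dimension to $s+2n+3$. The best
general bound known to us is $\max\{s+2n,\,s+n+5\}$. It follows from
G\"unther's smooth embeddings \cite{Gunther} and the analytic implicit function
theorem. These results use free maps, i.e.\ maps whose first and second
derivatives are linearly independent, and such maps do not exist below the
dimension $s+n$.

We show that the excess over $s$ need not grow with $n$.

\begin{theorem}\label{th:main}
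A closed real analytic Riemannian manifold $(V,g)$ of dimension $n\ge2$ has a
real analytic isometric embedding
\begin{enumerate}
\item in $\R^{s+12}$ if $n\ge17$;
\item in $\R^{s+3}$ if $V$ is parallelizable.
\end{enumerate}
\end{theorem}

Thus the optimal dimension is $n(n+1)/2+O(1)$. For example, every closed
orientable analytic $3$-manifold embeds analytically and isometrically in
$\R^9$. We do not determine the best constant, and we obtain no new general
bound for $n\le16$. In the smooth category Gromov conjectures that immersions
exist in dimension $s+1$ (\cite[Conjecture 3.A]{Gromov22}, cf.\
\cite{Gromov17}).

Analyticity comes from an approximation theorem which does apply in every
dimension $q\ge s+1$. We call an immersion {\em regular} if, at every point,
the complex characteristic cone of the linearized equation has codimension at
least two (Definition \ref{def:regular}). This is an open condition on the
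second fundamental form.

\begin{theorem}\label{th:approx}
Let $(V,g)$ be closed and real analytic. Every regular $C^\infty$ isometric
immersion $V\to\R^q$ is a $C^\infty$ limit of real analytic isometric
immersions.
\end{theorem}

To prove Theorem \ref{th:approx}, we regard the adjoint of the linearized
equation as a $D$-module on the space of jets of isometric immersions of the
given metric. We show that this module vanishes outside a set of arbitrarily
large codimension (Proposition \ref{prop:inverse}). We then move a smooth
solution off that set without changing its metric (Lemma \ref{lem:family}) and
apply Newton's method in a complex tube. Finally we construct regular smooth
solutions from suitable bundles of quadrics (Proposition \ref{prop:seed} and
Section \ref{sec:quadrics}).

The inversion of underdetermined operators by differential operators is due to
Gromov \cite[2.3.8]{PDR}, as is the idea of removing the singularities of an
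inverse along non-characteristic subvarieties. It was applied to non-free maps
by D'Ambra and Loi \cite{DL} and by De Leo \cite{DeLeo}. De Leo treats generic
maps of full $2$-rank with $q\ge s+n-\sqrt{n/2}+1/2$. Here the metric is
prescribed and we only need $q>s$. Recent results close to the Janet dimension,
for closed surfaces \cite{OpenAI} and locally for $n=4$ \cite{Long}, concern
smooth maps. Our smooth constructions use Nash's spirals \cite{Nash54},
K\"all\'en's iteration for amplitudes \cite{Kallen}, and repeated integration by
parts as in Cao, Hirsch and Inauen \cite{CHI}. The idea of adding fourth powers
of $1$-forms to the normal curvature is taken from \cite[3.1.5]{PDR}, and that
of an approximate right inverse from Zehnder \cite{Zehnder}.

\section{Characteristic cone and isometric jets}\label{sec:jets}

For maps $u,v:V\to\R^q$ we put $\Dsc u:=du\cdot du$ and
$(L_uv)_{ij}:=u_i\cdot v_j+u_j\cdot v_i$, where subscripts on maps denote
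derivatives. Then $\Dsc(u+v)=\Dsc u+L_uv+\Dsc v$. Let $u$ be an immersion with
normal space $\Nsc$ and second fundamental form $\II:S^2T_xV\to\Nsc$. Write
$v=\nu+X^\sharp$, where $\nu$ is normal and $X^\sharp$ is tangent with
$X^\sharp\cdot u_i=X_i$. Then
\begin{equation}\label{eq:L}
L_uv=\nabla^sX-2\nu\cdot\II,\qquad(\nabla^sX)_{ij}:=\nabla_iX_j+\nabla_jX_i,
\end{equation}
with the connection of $\Dsc u$. We put
$G_u(\sigma,\tau):=\II(\sigma)\cdot\II(\tau)$. For $\sigma\in S^2T_xV$ and a
covector $\xi$, the vector $(\sigma^{ij}\xi_j)_i$ is denoted by $\sigma\xi$.

\begin{definition}\label{def:regular}
Let $G$ be a positive semidefinite form on $S^2T_xV$. Its {\em characteristic
cone} $Z(G)$ consists of $0$ and the complex covectors $\xi$ for which there is
a complex $\sigma\ne0$ with $G\sigma=0$ and $\sigma\xi=0$. We call $G$
{\em regular} if $Z(G)$ has codimension at least $2$. An immersion $u$ is
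regular if $G_u$ is regular at every point.
\end{definition}

A form is regular if and only if some complex $2$-plane meets $Z(G)$ only at
$0$. Hence regularity is an open condition. It is preserved when a semidefinite
form is added. The symbol of (\ref{eq:L}) is
$$
p(\xi)(\nu,X):=(\xi_iX_j+\xi_jX_i)_{ij}-2\nu\cdot\II ,
$$
and its transpose is $\sigma\mapsto(-2\II(\sigma),2\sigma\xi)$. So for
$\xi\ne0$ the map $p(\xi)$ is onto if and only if $\xi\notin Z:=Z(G_u)$.
Regularity forces $n+\dim\Nsc>s$, because in the case of equality $\det p(\xi)$
is homogeneous of degree $n$ and vanishes on a hypersurface. Thus $q>s$. For
the same reason every regular form has rank greater than $s-n$.

For $\xi\notin Z$ let $\Nsc_\xi$ be the projection of ${\rm Ker}\,p(\xi)$ to the
normal space. It has dimension $q-s$. Let $\gk_k$ be the space of homogeneous
polynomial maps $\nu:T_xV\to\Nsc$ of degree $k$ such that
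$p(\partial)(\nu,X)=0$ for some $X$ homogeneous of degree $k+1$. We have
$\gk_0=\Nsc$ and $\gk_1=T_x^*V\otimes\Nsc$. For $k\ge1$, $X$ is determined by
$\nu$, since Euclidean Killing fields have degree at most one.

\begin{lemma}\label{lem:symbol}
Assume that $Z$ has codimension at least $2$.
\begin{enumerate}
\item Every homogeneous $S^2T_x^*V$-valued polynomial of degree $k$ equals
$p(\partial)(\nu,X)$ with $\nu,X$ homogeneous of degrees $k,k+1$. Hence
$\dim\gk_k$ depends only on $n,q,k$.
\item If $U$ is a Zariski dense set of covectors disjoint from $Z$, then the
elements $\xi^k\nu$ with $\xi\in U$, $\nu\in\Nsc_\xi$ span $\gk_k\otimes\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let polynomials $f(\xi)$ act on polynomials in $x$ by $f(\partial)|_{x=0}$. The
transpose of $p(\partial)$ is multiplication by ${}^tp(\xi)$, which is
injective. This proves the first assertion.

Clearly $\xi^k\nu\in\gk_k\otimes\C$. Suppose that $f(\xi)$, homogeneous of
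degree $k$ with values in the dual of $\Nsc$, annihilates these elements. By
density, $(f(\xi),0)$ annihilates ${\rm Ker}\,p(\xi)$ for every $\xi\notin Z$.
Hence $(f,0)={}^tp(\xi)\sigma(\xi)$ with a unique $\sigma$, which is algebraic
off $Z$ and homogeneous of degree $k$. As $Z$ has codimension at least $2$,
$\sigma$ is a polynomial. Thus
$f(\partial)\nu=\sigma(\partial)p(\partial)(\nu,X)=0$ for all $\nu\in\gk_k$.
\end{proof}

The proof applies equally to a complex linear map $\II$, with $Z$ defined by
the rank of $p(\xi)$.

Now let $g$ be analytic and put $J^k:=J^k(V,\R^q)$. For $k\ge2$ let
$\Esc^{k+1}\subset J^{k+1}$ be the set of jets that are regular at the base
point and satisfy $j^k(\Dsc u-g)=0$. Let $\Rsc^k$ be its image in $J^k$, and let
$\Rsc^1$ be the manifold of isometric $1$-jets.

\begin{proposition}\label{prop:jets}
Let $k\ge2$.
\begin{enumerate}
\item The equations $j^k(\Dsc u-g)=0$ have independent differentials along
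$\Esc^{k+1}$, and $\Rsc^k$ is an analytic submanifold of $J^k$.
\item $\Rsc^k\to\Rsc^{k-1}$ is a submersion with vertical tangent spaces
$\gk_k$. It is an affine bundle if $k\ge3$.
\item The fibres of $\Rsc^k\to V$ have dimension $s+\sum_{j=0}^k\dim\gk_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work at the origin of a chart. If $\nu=O(|x|^j)$ and $X=O(|x|^{j+1})$, then
(\ref{eq:L}) is $O(|x|^j)$, and its part of degree $j$ is $p(\partial)$ applied
to the leading terms. By Lemma \ref{lem:symbol}, $L_u$ is onto on formal power
series. So the equations are independent even along the fibres over $V$, and
$\Esc^{k+1}\to V$ is a submersion. The normal components of the derivatives of
order $k+1$ do not occur in the equations. By Christoffel's formula, their
tangential components are analytic functions of the $k$-jet. Hence, in suitable
coordinates, $\Esc^{k+1}$ is the product of $\Rsc^k$ and a vector space. This
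gives (1).

Let $k\ge3$, $\Dsc u-g=O(|x|^k)$ and $v=\nu+X^\sharp=O(|x|^k)$. Then
$\Dsc v=O(|x|^{k+1})$. Consider the condition $\Dsc(u+v)-g=O(|x|^{k+1})$. In
degree $k-1$ it says that $X=O(|x|^{k+1})$. In degree $k$ it prescribes the
value of $p(\partial)$ on the leading terms. This is a solvable linear system
of constant rank, which proves (2) for $k\ge3$. For $k=2$ the same computation
for the linearized equation gives the vertical tangent space. The map
$\Rsc^2\to\Rsc^1$ is a submersion because $\Rsc^2\to V$ is one and the Euclidean
motions act transitively on the fibres of $\Rsc^1\to V$. These fibres have
dimension $s+\dim\gk_0+\dim\gk_1$, and (3) follows.
\end{proof}

\section{Inversion of the linearized operator}\label{sec:inversion}

Let $g$ be analytic and fix a compatible sequence of points $z_k\in\Rsc^k$. Let
$\Osc_k$ be the ring of germs at $z_k$ of complex valued analytic functions on
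$\Rsc^k$, and put $\Osc:=\bigcup_k\Osc_k$. Each $\Osc_k$ is a convergent power
series ring, and $\Osc_{k+1}$ arises from it by adjoining variables. So prime
ideals extend to prime ideals of the same height. By Proposition
\ref{prop:jets}, $\Osc$ is the ring of germs of functions of finitely many jet
variables modulo all the total derivatives of $\Dsc u-g$. Therefore the total
derivatives $D_1,\dots,D_n$ act on $\Osc$.

We regard $L=L_u$ as a matrix over the ring $\Osc[D]$ of differential
operators. Its formal adjoint is
$$
L^*\sigma=-2D_j(\sigma^{ij}u_i).
$$
This formula is independent of coordinates if $\sigma$ is viewed as a tensor
density. Let $M$ be the left $\Osc[D]$-module with generators
$\sigma^{ij}=\sigma^{ji}$ and relations $L^*\sigma=0$. Put
$$
I:=\{\Delta\in\Osc\mid\Delta\sigma=0\mbox{ in }M\},\qquad I_k:=I\cap\Osc_k .
$$
Thus $\Delta\in I$ if and only if $PL^*=\Delta\cdot{\rm id}$ for some matrix $P$
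over $\Osc[D]$.

\begin{lemma}\label{lem:generic}
The ideal $I$ is not zero.
\end{lemma}

\begin{proof}
Differential operators over the fraction field of the real germs form an Ore
domain, and $q>s$. So there is a nonzero column $K$ of such operators with
$LK=0$. Multiplying $K$ on the right by a power of a common denominator, we may
assume that its coefficients are real elements of $\Osc$.

Let $w$ be a differential indeterminate and put $v:=Kw$. The derivation
$\delta:=\sum_\alpha D^\alpha v\cdot\partial/\partial u_\alpha$ commutes with the
$D_i$. It is well defined on $\Osc$, since $\delta(\Dsc u-g)=Lv=0$. Applying it
to the coefficients of $LK=0$ gives $L_vK+L\,\delta K=0$. Taking adjoints, we
get
$$
2K^*D_j(\sigma^{ij}D_iKw)=(\delta K)^*L^*\sigma .
$$
Both sides are linear in the $D^\alpha w$, and on the right the coefficient of
each $D^\alpha w$ vanishes in $M$. Let $k(\xi)$ be the principal symbol of $K$.
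The left side, as an operator on $w$, has the principal symbol
$\pm2\sigma(\xi,\xi)\,k(\xi)\cdot k(\xi)$. So all the coefficients of this
polynomial in $\xi$ vanish in $M$. As $k$ is real and nonzero, $k\cdot k\ne0$.
Hence these coefficients are $\Osc$-linear forms of rank $s$ in the
$\sigma^{ij}$. A nonzero maximal minor of them belongs to $I$.
\end{proof}

\begin{lemma}\label{lem:nonchar}
Let $\pk\ne0$ be a minimal prime over $I_k$. Then there is $f\in\pk$ such that
$p(Df)$ has rank $s$ modulo $\pk\Osc$, where $Df:=(D_1f,\dots,D_nf)$.
\end{lemma}

\begin{proof}
Assume the contrary. We work at complex jets near the $z_j$, where Lemma
\ref{lem:symbol} still holds. Let $W$ be the zero set of $\pk$.

Suppose $k\ge2$ and let $f\in\pk$. Over a point of $W$, add $t\xi^{k+1}\nu$ to
the $(k+1)$-jet, where $\xi\notin Z$ and $\nu\in\Nsc_\xi$. This leaves $\II$
unchanged and adds $(k+1)t\,df(\xi^k\nu)\,\xi$ to $Df$. The result stays in $Z$
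by assumption. The algebraic cone $Z$ contains no line with direction $\xi$,
so $df(\xi^k\nu)=0$. By Lemma \ref{lem:symbol}, $df$ vanishes on $\gk_k$ along
$W$. Thus $\pk$ is stable under differentiation along the fibres of
$\Rsc^k\to\Rsc^{k-1}$. It is therefore generated by $\pk\cap\Osc_{k-1}$.
Repeating this, we see that $\pk$ is generated by $\pk\cap\Osc_1$.

An infinitesimal Euclidean motion is a derivation of $\Osc$ which preserves each
$\Osc_k$, commutes with the $D_i$, and multiplies $L^*$ on the left by a constant
matrix. Hence it preserves $I_k$ and its minimal primes. These derivations span
the directions of the fibres of $\Rsc^1\to V$. So $\pk$ is generated by
functions of $x$ alone.

Choose one of these functions and a smooth point $x$ of their common zero set
at which its differential $\xi$ is nonzero. Then $p(\xi)$ has rank less than $s$
on an open part of the fibre of $\Rsc^2$ over $x$. Where this rank is maximal,
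choose a holomorphic $\tau\ne0$ with $\tau\xi=0$ and $\II(\tau)=0$.
Differentiation in the direction $\zeta^2\nu\in\gk_2$ gives
$$
\tau(\zeta,\zeta)\,\nu\in\II(S^2{\rm Ker}\,\xi)\qquad
(\zeta\notin Z,\ \nu\in\Nsc_\zeta).
$$
By Lemma \ref{lem:symbol} with $k=0$, these vectors span the normal space. Hence
$q-n\le s-n$, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:inverse}
For sufficiently large $k$, the zero set of $I_k$ is empty or has codimension
greater than $n$.
\end{proposition}

\begin{proof}
Take $k$ with $I_k\ne0$, and let $\pk$ and $f$ be as in Lemma
\ref{lem:nonchar}. We claim that the localization of $M$ at $\pk\Osc$ is zero.
Since $\pk$ is minimal over $I_k$, we have $f^m\sigma=0$ in this localization
for some $m$. Take the least such $m$, suppose $m\ge1$, and put
$\tau:=f^{m-1}\sigma\ne0$. Then $f^mD_j\sigma=-m(D_jf)\tau$. The normal part of
$L^*\sigma=0$ gives $\II(\tau)=0$. Multiplying $L^*\sigma=0$ by $f^m$ gives
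$\tau Df=0$. So ${}^tp(Df)\tau=0$. This matrix has an invertible maximal minor,
whence $\tau=0$. This contradiction proves the claim.

The claim means that $I\not\subset\pk\Osc$. As $I_k$ has finitely many minimal
primes, there is $k'$ such that $I_{k'}$ lies in none of their extensions. Then
$I_{k'}$ is the unit ideal or has larger height than $I_k$. We repeat this until
the height exceeds $n$.
\end{proof}

\section{Oscillating solutions and smooth correction}\label{sec:correction}

In this section maps and tensors may depend smoothly on a parameter in a fixed
torus $B$. We denote by $\|\cdot\|_j$ the $C^j$ norm on $V\times B$. We write
$f=O_\mu(b)$ if $\|f\|_j\le C_jb\mu^j$ for all $j\ge0$, with $C_j$ independent of
the large parameters. The symbol $O(b)$ refers to the $C^0$ norm. We assume
$q>s$ and put $\ii:=\sqrt{-1}$.

\begin{lemma}\label{lem:wkb}
Let $1\le T\le\ell\le\lambda$ and fix $N$. Let $u$ be an immersion with $\Dsc u$
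bounded below, $du=O_\ell(1)$ and $\II=O_\ell(T)$. Let $\psi$ be a fixed
function without critical points near a compact set $\Gamma$, and assume that
$T^{-2}G_u$ is uniformly positive on $S^2{\rm Ker}\,d\psi$ there. Then there are
linear differential operators $P,W$ such that, for data supported in $\Gamma$,
the following holds.
\begin{enumerate}
\item If $f=O_\ell(b)$ is a symmetric tensor, then $Pf=O_\ell(b/T)$ and
$$L_u(e^{\ii\lambda\psi}Pf)=e^{\ii\lambda\psi}f+O_\lambda(b(\ell/\lambda)^N).$$
\item If $\nu=O_\ell(b)$ has values in $\Nsc_{d\psi}$, then
$W\nu=\nu+O_\ell(b\ell/\lambda)$ and
$$L_u(e^{\ii\lambda\psi}W\nu)=O_\lambda(Tb(\ell/\lambda)^N).$$
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:L}) we have
$$
e^{-\ii\lambda\psi}L_u\bigl(e^{\ii\lambda\psi}
(T^{-1}\nu'+(\ii\lambda)^{-1}X^\sharp)\bigr)
=p(d\psi)(T^{-1}\nu',X)+(\ii\lambda)^{-1}\nabla^sX .
$$
As a map of $(\nu',X)$, the first term has a right inverse which is $O_\ell(1)$.
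The second term maps $O_\ell(b)$ to $O_\ell(b\ell/\lambda)$. So $N$ terms of the
Neumann series give $P$. For (2), take $\nu'=T\nu$ and the $X=O_\ell(Tb)$ with
$p(d\psi)(\nu,X)=0$. The remainder is $O_\ell(Tb\ell/\lambda)$, and we remove it
by means of $P$.
\end{proof}

\begin{lemma}\label{lem:decomposition}
Let $g_0$ be a metric and $G_0$ a continuous field of regular forms. There are
finitely many smooth functions $\chi_i$ and, near ${\rm supp}\,\chi_i$, functions
$\phi_i$ and linear forms $\Lambda_i$ on $S^2T^*V$ such that
$d\phi_i\notin Z(G_0)$, $\Lambda_i(g_0)>0$, and
$$
h=\sum_i\chi_i^2\Lambda_i(h)\,d\phi_i^2\qquad\mbox{for all }h\in S^2T^*V.
$$
\end{lemma}

\begin{proof}
At a given point, choose $s$ covectors whose squares form a basis in which $g_0$
has positive coefficients. Move them slightly off $Z(G_0)$ and extend them to
differentials of functions. Take the dual basis, and use a partition of unity
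consisting of squares.
\end{proof}

\begin{proposition}\label{prop:correction}
Fix $g_0,G_0$ as above and $A\ge1$. There is $\eta>0$ such that for every
$\gamma>0$ there exist $r$ and $\mu_*$ with the following property. Let
$\mu\ge\mu_*$ and $1\le T\le\mu$, and let $u,g$ be smooth with
\begin{gather}
\|u\|_1\le A,\quad\|u\|_2\le AT,\quad\|g-g_0\|_0\le\eta,\quad
\|T^{-2}G_u-G_0\|_0\le\eta,\label{eq:H1}\\
\|u\|_r+\|g\|_r\le\mu^r,\qquad\|g-\Dsc u\|_0\le T^2\mu^{-2-\gamma}.\label{eq:H2}
\end{gather}
Then there is a smooth $\tilde u$ with $\Dsc\tilde u=g$ such that
$$
\|\tilde u-u\|_1\le\mu^{-\gamma/3},\qquad
\|\tilde u-u\|_k\le T\mu^{-\gamma/3}\quad(k\le2+\gamma/10).
$$
\end{proposition}

\begin{proof}
Take the data of Lemma \ref{lem:decomposition} and put
$\psi_{i\beta}:=c_{i\beta}\phi_i$ for $\beta=1,\dots,q$. We let the positive
constants $c_{i\beta}$ increase so rapidly that the sum and the difference of
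two distinct phases have differentials outside $Z(G_0)$ on the intersection of
the corresponding supports. Choose $\eta$ so that all these conditions, and
$\Lambda_i>0$, persist uniformly within distance $3\eta$ of $G_0$ and $g_0$.

We first describe one stage, assuming (\ref{eq:H1}) only with $2A$ and $2\eta$.
Fix $0<\kappa\le\min\{1,\gamma\}/100$ and put
$$
\ell:=\mu^{1+\kappa},\quad\lambda:=\mu^{1+2\kappa},\quad
a:=T\mu^{-1-\gamma/2+\kappa},\quad
\theta:=a\lambda/T=\mu^{-\gamma/2+3\kappa}\ge a .
$$
For large $r$ and $\mu$ we shall find $w$ with
\begin{equation}\label{eq:stage}
\|w\|_j\le C_ja\lambda^{j-1}\quad(j\ge1),\qquad
\|g-\Dsc(u+w)\|_0\le Ca^2\theta ,
\end{equation}
where the constants do not depend on $u,g,T,\mu$. Take $N$ so large that
$(\ell/\lambda)^N\le\mu^{-2-3\gamma/2}$; this bound is at most $a^2\theta$.

Let $f\mapsto\bar f$ be a standard smoothing operator at frequency $\ell$, so
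that $\|\bar f\|_{i+j}\le C\ell^j\|f\|_i$ and
$\|f-\bar f\|_i\le C\ell^{-j}\|f\|_{i+j}$. Put $e:=g-\Dsc u$. We have
$\|e\|_{r-1}\le C\mu^r$. Hence for large $r$ both $\|u-\bar u\|_2$ and
$\|e-\bar e\|_0$ are $O(a^2\theta)$. Lemma \ref{lem:wkb} applies to $\bar u$.
The tensor $h_*:=\Dsc\bar u+a^{-2}\bar e$ is $O_\ell(1)$ and equals $g+o(1)$.

Let $\Pi_i$ be the orthogonal projection onto the space $\Nsc_{d\phi_i}$ of
$\bar u$, and let ${\bf e}_\beta$ be the standard basis of $\R^q$. For
$h=O_\ell(1)$ near $h_*$ put
$$
b_i:=\chi_i\Bigl(\frac{2\Lambda_i(h)}{q-s}\Bigr)^{1/2},\qquad
w_1:={\rm Re}\sum_{i,\beta}\frac{a}{\lambda c_{i\beta}}\,
e^{\ii\lambda\psi_{i\beta}}\,W(b_i\Pi_i{\bf e}_\beta).
$$
Then $w_1=O_\lambda(a/\lambda)$ and $L_{\bar u}w_1=O(a^2\theta)$. Since
$\sum_\beta|\Pi_i{\bf e}_\beta|^2=q-s$, we have
$$
\Dsc w_1=a^2(h+R(h))+{\rm Re}\sum_\psi e^{\ii\lambda\psi}f_\psi ,\qquad
R(h)=O_\ell(\ell/\lambda),\quad f_\psi=O_\ell(a^2).
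$$
Here $\psi$ runs over the doubles of the phases and the sums and differences of
distinct ones, and $f_\psi$ is supported in the corresponding intersection.
As $W$ is linear, $h-h'=O_\ell(b)$ implies $R(h)-R(h')=O_\ell(b\ell/\lambda)$.
So $N$ iterations of $h\mapsto h_*-R(h)$, starting from $h_*$, give an $h$ with
$h+R(h)=h_*+O(\theta)$. We fix this $h$ and put
$$
w_2:=-{\rm Re}\sum_\psi e^{\ii\lambda\psi}Pf_\psi=O_\lambda(a\theta/\lambda),
\qquad w:=-\tfrac12a^2\bar u+w_1+w_2 .
$$
The first part of (\ref{eq:stage}) is clear. Modulo $O(a^2\theta)$ we have
$$
\Dsc(u+w)\equiv\Dsc u+L_{\bar u}w+\Dsc w_1
\equiv\Dsc u-a^2\Dsc\bar u+a^2h_*\equiv g ,
$$
which is the second part.

For large $\mu$, (\ref{eq:stage}) and the choice of $\kappa$ give
\begin{gather*}
\|w\|_1\le\mu^{-0.35\gamma},\qquad
\|w\|_k\le T\mu^{-0.35\gamma}\quad(k\le2+\gamma/10),\\
\|u+w\|_r+\|g\|_r\le\lambda^r,\qquad
\|g-\Dsc(u+w)\|_0\le T^2\lambda^{-2-5\gamma/4}.
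\end{gather*}
We repeat the stage with $(u+w,\lambda)$ in place of $(u,\mu)$, keeping $T$ and
$\kappa$ fixed. If the initial $\mu$ is large, the sums of the increments
satisfy the bounds of the proposition. Therefore (\ref{eq:H1}) remains valid
with $2A$ and $2\eta$.

The first estimate in (\ref{eq:stage}) holds for every $j$. So after finitely
many stages (\ref{eq:H2}) holds for the exponent $5\gamma/4$ and the integer $r$
belonging to it, and the current $\mu$ exceeds the threshold for that exponent.
From then on we use $5\gamma/4$, then $(5/4)^2\gamma$, and so on. This only
improves the bounds on the increments. As the exponent tends to infinity, the
increments are summable in every $C^k$ norm. The limit is the required
$\tilde u$.
\end{proof}

\section{Analytic approximation}\label{sec:approximation}

Let $g$ be analytic and let $u$ be a regular smooth isometric immersion.

\begin{lemma}\label{lem:family}
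Let $k\ge2$ and let $\Omega$ be a neighborhood of $j^ku(V)$ in $\Rsc^k$. There is
a smooth family $U_t$ of isometric immersions, with $t$ in a Euclidean ball,
such that $(x,t)\mapsto j^kU_t(x)$ is a submersion into $\Omega$.
\end{lemma}

\begin{proof}
At each point, the vectors $(\xi^j\nu)_{0\le j\le k}$ with real $\xi\notin Z$ and
$\nu\in\Nsc_\xi$ span $\bigoplus_{j\le k}\gk_j$. This follows from Lemma
\ref{lem:symbol}, since rescaling $\xi$ separates the degrees. By compactness
there are finitely many local functions $\psi$ with $d\psi\notin Z$, and
compactly supported fields $\nu\in\Nsc_{d\psi}$, such that the corresponding
vectors span this space at every point. Apply Lemma \ref{lem:wkb} with
$T=\ell=1$, $\lambda=\mu$ and large $N$. Let $v_a=O_\mu(1)$ run over the real
and imaginary parts of the fields $e^{\ii\mu\psi}W\nu$.

Take $\gamma:=10k\ge20$ and $\epsilon:=\mu^{-\gamma/2-3}$. For a bounded vector
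$y$ and a bounded symmetric matrix $\tau$ put
$$
u_y:=u+\epsilon^{1/2}\sum y_av_a,\qquad
g_{y,\tau}:=g+\sum(\epsilon y_ay_b-\epsilon^2\tau_{ab})\,dv_a\cdot dv_b .
$$
We regard $(y,\tau)$ as fixed functions on a torus $B$ which are coordinates
centered at one point. We have $\Dsc u_y-g_{y,\tau}=O(\mu^{-\gamma-4})$. For
large $\mu$, Proposition \ref{prop:correction} with $T=1$ gives $c(y,\tau)$ with
$\Dsc(u_y+c)=g_{y,\tau}$ and $\|c\|_{k+1}\le\mu^{-\gamma/3}$. Now substitute
$y=\epsilon^{1/2}t$ and $\tau_{ab}=t_at_b$. Then $g_{y,\tau}=g$, so the maps
$U_t:=u_y+c$ are isometric. Their jets lie in $\Omega$, and
$$
\bigl\|\epsilon^{-1}\partial_{t_a}U_t|_{t=0}-v_a\bigr\|_k
\le C\epsilon^{-1/2}\mu^{-\gamma/3}=C\mu^{3/2-\gamma/12}\longrightarrow0 .
$$

We enlarge the family by composing with Euclidean motions. To compute its rank
at $(x,0)$, use the rescaled jets $(\mu^{-j}\partial^jv(x))_{j\le k}$ of the
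variations $v$. The rescaled jet of $e^{\ii\mu\psi}W\nu$ is
$e^{\ii\mu\psi}((\ii\,d\psi)^j\nu)_{j\le k}+O(1/\mu)$. The tangential
translations, and $\mu$ times the tangential rotations about $U_0(x)$, give $s$
further vectors. Up to $o(1)$ these are independent tangential jets of orders
$0$ and $1$. All estimates are uniform in $x$. Hence for large $\mu$ the rank in
the parameters is at least $s+\sum_{j\le k}\dim\gk_j$ at every $(x,0)$. By
Proposition \ref{prop:jets} the map is a submersion along $V\times\{0\}$, and it
remains to shrink the ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:approx}]
Apply Proposition \ref{prop:inverse} at each point of $j^\infty u(V)$. By
compactness we obtain integers $m$ and $k\ge m+2$, a neighborhood $\Omega$ of
$j^ku(V)$ in $\Rsc^k$, and an open set $\Omega'\subset\Omega$ with the following
properties. Locally on $\Omega'$ there is an operator $P$ of order at most $m$,
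with real analytic coefficients, such that $PL^*={\rm id}$. The set
$\Omega\setminus\Omega'$ is covered by countably many submanifolds of
codimension greater than $n$. Their inverse images under the submersion of
Lemma \ref{lem:family} have smaller dimension than the ball. So
$j^kU_t(V)\subset\Omega'$ for almost all $t$. Since $k$ can be taken arbitrarily
large and $\Omega$ arbitrarily small, we may assume from now on that
$j^ku(V)\subset\Omega'$.

We use Theorem B for real analytic manifolds \cite{HCartan,Grauert}: coherent
analytic sheaves have no higher cohomology. The map $P\mapsto PL^*$ is a
homomorphism of analytic vector bundles over $\Omega'$, so its kernel is
coherent. Hence there is a global $P$ on $\Omega'$ with $PL^*={\rm id}$. By the
same theorem its coefficients extend analytically to a neighborhood of
$\Omega'$ in $J^k$. The coefficients of $E:=PL^*-{\rm id}$ vanish on $\Omega'$.
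By Proposition \ref{prop:jets} (1), at a jet $j^{k+1}w$ in a fixed complex
neighborhood ${\cal U}$ of $j^{k+1}u(V)$ they are bounded by
$C|j^k(\Dsc w-g)|$.

Let $V_\rho$ be the $\rho$-neighborhood of $V$ in a complexification, and let
$|\cdot|_\rho$ be the supremum norm there. Let $w$ be holomorphic on $V_\rho$
and real on $V$, with $(k+1)$-jets in ${\cal U}$. Put $e:=g-\Dsc w$ and
$v:=P_w^*e$. Then $g-\Dsc(w+v)=-E_w^*e-\Dsc v$. Cauchy's estimates give
constants $C$ and $d$ with
\begin{equation}\label{eq:newton}
|j^{k+1}v|_{\rho-\delta}\le C\delta^{-d}|e|_\rho,\qquad
|g-\Dsc(w+v)|_{\rho-\delta}\le C\delta^{-d}|e|_\rho^2 .
\end{equation}

To start the iteration, embed $V$ analytically in a Euclidean space
\cite{Grauert} and extend $u$ to a smooth map with compact support. Multiply its
Fourier transform by an even cutoff function of radius $1/\rho$. We obtain
entire maps $w_\rho$, each derivative of which is bounded on $V_\rho$ uniformly
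in $\rho$. Moreover $\|w_\rho-u\|_j=O(\rho^N)$ on $V$ for all $j$ and $N$. So
the jets of $w_\rho$ on $V_\rho$ approach $j^{k+1}u(V)$, and Taylor's formula
gives $|g-\Dsc w_\rho|_\rho=O(\rho^N)$ for all $N$.

Now iterate (\ref{eq:newton}) with $\delta=\rho/4,\rho/8,\dots$. For small
$\rho$ the errors converge quadratically. The sum of the norms $|j^{k+1}v|$ is
$O(\rho^{N-d})$, so the jets stay in ${\cal U}$. The limit is holomorphic on
$V_{\rho/2}$, and it is real and isometric on $V$. By Cauchy's estimates it
tends to $u$ in $C^\infty$ as $\rho\to0$.
\end{proof}

\section{Spirals and regular embeddings}\label{sec:spirals}

In this section $g$ is a smooth metric, and $\nabla^2$ is its Hessian. We first
record the effect of one Nash spiral. Let $u$ satisfy
\begin{equation}\label{eq:lip}
|u(x)-u(y)|\ge c\,{\rm dist}(x,y),\qquad du=O_\mu(1).
\end{equation}
Let $n_1,n_2=O_\mu(1)$ be orthonormal normal fields. Let $b=O_\mu(\alpha)$ with
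$\alpha\le1$, and let $\phi$ be defined near ${\rm supp}\,b$ with
$d\phi=O_\mu(1)$. For large $\mu'/\mu$ put
$$
f:=n_1\cos\mu'\phi+n_2\sin\mu'\phi,\qquad u':=u+bf/\mu' .
$$

\begin{lemma}\label{lem:spiral}
The map $u'$ satisfies (\ref{eq:lip}) with $c/2$ and $\mu'$, and
\begin{align*}
\Dsc u'&=\Dsc u+b^2d\phi^2-2(b/\mu')f\cdot\nabla^2u+O(\alpha^2\mu/\mu'),\\
\nabla^2u'&=\nabla^2u-\mu'bf\,d\phi^2+O(\alpha\mu).
\end{align*}
There is an isometry $\Pi=O_{\mu'}(1)$ from the normal bundle of $u$ to that of
$u'$ with $\Pi={\rm id}+O(\alpha)$.
\end{lemma}

\begin{proof}
The two formulas follow by differentiation. We have $du'=O_{\mu'}(1)$, and the
projection of $du'$ to the old tangent space is $du+O(\mu/\mu')$. Hence the
orthogonal projection of the old normal space to the new one is uniformly
invertible. Its isometric polar factor is $\Pi$.

Put $\delta:={\rm dist}(x,y)$. The lower bound in (\ref{eq:lip}) is clear if
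$\delta\ge C/\mu'$ with a large $C$. Otherwise project $u'(y)-u'(x)$ to the
tangent space of $u$ at $x$. The projection has length at least
$c\delta-O(\mu\delta^2)-O(\mu\delta/\mu')\ge c\delta/2$.
\end{proof}

\begin{proposition}\label{prop:seed}
Let $H$ be a vector bundle on $V$ such that $TV\oplus H$ is stably trivial, and
let $\pi:H\to S^2T^*V$ be a homomorphism. Assume that there are finitely many
smooth sections $h_i$ of $H$ and $1$-forms $\omega_i$ with $\pi h_i=\omega_i^2$
such that $G_0:=\sum\omega_i^2\otimes\omega_i^2$ is regular everywhere. Then $g$
is induced by a regular smooth embedding in $\R^q$, where
$q=n+{\rm rank}\,H+2$.
\end{proposition}

\begin{proof}
Since ${\rm rank}\,H\ge{\rm rank}\,G_0>s-n$, we have $q\ge s+3\ge2n+1$. Take an
embedding $u_*:V\to\R^q$, scaled so that $\Dsc u_*$ is small. Its normal bundle
has rank greater than $n$ and is stably isomorphic to $H\oplus\R^2$. Hence it is
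isomorphic to $H\oplus\R^2$. We give $H$ a fibre metric and denote the basis of
$\R^2$ by ${\bf e}_1,{\bf e}_2$.

Let $\lambda$ be a large parameter and $K$ an integer to be specified. Fix a
partition of unity by squares subordinate to charts. In each chart multiply it
by a periodic partition by $2^n$ squares of mesh $\lambda^{-K}$, each member of
which is supported in a union of disjoint cubes. Repeat each pair
$(h_i,\omega_i)$ once for each member, and renumber. We get triples
$(\beta_j,h_j,\omega_j)$, $1\le j\le m$, with $m$ independent of $\lambda$ and
$K$, such that
$$
G_0=\sum\beta_j^2\,\omega_j^2\otimes\omega_j^2,\qquad\beta_j=O_{\lambda^K}(1).
$$
On each cube of ${\rm supp}\,\beta_j$ choose a linear function $\varphi_j$ with
$d\varphi_j=\omega_j+O(\lambda^{-K})$. Now put
$$
r_j:=3^{m-j}\ \ (1\le j\le m),\qquad K:=r_0:=r_1,\qquad
\alpha_j:=\lambda^{-(r_1+\cdots+r_j)} .
$$
These numbers are chosen so that
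\begin{equation}\label{eq:exponents}
\alpha_j^2\lambda^{-r_j}=\lambda^{-3K}\qquad(1\le j\le m).
\end{equation}

The tensor $h:=g-\Dsc u_*-\sum\alpha_j^2\beta_j^2d\varphi_j^2$ is
$O_{\lambda^K}(1)$ and close to $g$. Decompose it by Lemma
\ref{lem:decomposition}. Add to $u_*$ one spiral for each term, with
$b=\chi_i\Lambda_i(h)^{1/2}$. We start from $\mu=\lambda^K$, multiply the
frequency by $\lambda^{3K}$ each time, and transport the normal bundle by $\Pi$.
By Lemma \ref{lem:spiral} we obtain $u_0$ with
$$
\Dsc u_0=g-\sum\alpha_j^2\beta_j^2d\varphi_j^2+O(\lambda^{-3K}).
$$
It satisfies (\ref{eq:lip}) for a fixed power $\mu_0$ of $\lambda$, and there is
an isometry $R_0=O_{\mu_0}(1)$ from $H\oplus\R^2$ to its normal bundle.

Next we define positive endomorphisms of $H$ by
$$
S_j:=\Bigl(\lambda^{-2K}{\rm id}+\sum_{i\le j}\beta_i^2\,h_i\otimes h_i\Bigr)^{1/2}
\qquad(0\le j\le m).
$$
Let $\Theta_j$ be the endomorphism of $H\oplus\R^2$ which fixes ${\bf e}_2$,
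sends ${\bf e}_1$ to the unit vector in the direction of
${\bf e}_1+\beta_jS_{j-1}^{-1}h_j$, and satisfies
\begin{equation}\label{eq:Theta}
\Theta_jS_jy=S_{j-1}y-\beta_j\langle h_j,y\rangle{\bf e}_1\qquad(y\in H).
\end{equation}
It is orthogonal, and it is the identity where $\beta_j=0$. Replacing $\mu_0$ by
a larger power of $\lambda$, we may assume $\Theta_j=O_{\mu_0}(1)$. Put
$T:=\lambda^K\mu_0$ and $\mu_j:=T/\alpha_j$. Then
$\mu_{j-1}/\mu_j\le\lambda^{-r_j}$.

Given $u_{j-1}$ and $R_{j-1}$, let $u_j$ be the result of the spiral with
$n_i=R_{j-1}{\bf e}_i$, $b=\alpha_j\beta_j$, $\phi=\varphi_j$ and $\mu'=\mu_j$.
Put
$$
R_j:=\Pi R_{j-1}\varrho_j\Theta_j\varrho_j^{-1}=O_{\mu_j}(1),
$$
where $\varrho_j$ rotates $\R^2$ by the angle $\mu_j\varphi_j$ and fixes $H$. The
conjugate $\varrho_j\Theta_j\varrho_j^{-1}$ is extended by the identity outside
the cubes. We claim that
\begin{equation}\label{eq:hessian}
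\nabla^2u_j=TR_jS_j\pi^*+O(T\lambda^{-r_j}).
\end{equation}
For $j=0$ both $\nabla^2u_0$ and $TR_0S_0\pi^*$ are $O(T\lambda^{-K})$. The
$j$-th spiral has $f=R_{j-1}\varrho_j{\bf e}_1$, and it adds
$-T\beta_jf\omega_j^2+O(T\lambda^{-r_j})$ to the Hessian. By (\ref{eq:Theta})
and $\pi h_j=\omega_j^2$, the term $TR_jS_j\pi^*$ changes by the same amount up
to $O(T\alpha_j)$. This proves (\ref{eq:hessian}).

The vector $f$ is orthogonal to $R_{j-1}H$. Hence (\ref{eq:hessian}) gives
$f\cdot\nabla^2u_{j-1}=O(T\lambda^{-r_j})$. By Lemma \ref{lem:spiral} and
(\ref{eq:exponents}) we get
$$
\Dsc u_j=\Dsc u_{j-1}+\alpha_j^2\beta_j^2d\varphi_j^2+O(\lambda^{-3K}).
$$
Thus $u:=u_m$ and $\mu:=\mu_m$ satisfy $du=O_\mu(1)$, $\|u\|_2\le CT$, and
$$
g-\Dsc u=O(T^2\mu^{-2}\lambda^{-1}),\qquad
T^{-2}G_u=\pi S_m^2\pi^*+O(\lambda^{-1})=G_0+O(\lambda^{-1}).
$$
As $\mu$ is a fixed power of $\lambda$, the equation $\mu^\gamma=\lambda^{1/2}$
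defines a fixed $\gamma>0$. So Proposition \ref{prop:correction} applies for
large $\lambda$. The resulting isometric map $\tilde u$ is regular, because
$T^{-2}G_{\tilde u}\to G_0$. It is an embedding, because $u$ satisfies
(\ref{eq:lip}) with a fixed $c$ and $\|\tilde u-u\|_1\to0$.
\end{proof}

\begin{example}\label{ex:parallel}
Let $V$ have a global coframe $\vartheta_1,\dots,\vartheta_n$, and let the
$\omega_i$ be the forms $\pm\vartheta_1\pm\cdots\pm\vartheta_n$. Their squares
span the trivial bundle $H$ of tensors with equal diagonal entries, which has
rank $s-n+1$. The kernel of $G_0$ consists of the traceless diagonal tensors. A
nonzero one has at least two nonzero entries. Hence every $\xi\in Z(G_0)$ has at
least two vanishing coordinates, and $G_0$ is regular. Proposition
\ref{prop:seed} applies with $q=s+3$.
\end{example}

\section{Bundles of quadrics}\label{sec:quadrics}

For general $V$ the bundle $H$ must represent the stable normal bundle, and yet
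contain many squares of real covectors. We define it by quadratic equations
which become linear when six coordinates are fixed. We begin with a dimension
count.

\begin{lemma}\label{lem:pencil}
Let $Y,E,W$ be complex vector spaces of dimensions $b\ge5$, $e\ge1$ and
$m\ge e+3$. For $A\in{\rm Hom}(Y\otimes E,W)$ put
$$
D(A):=\{y\in Y\mid A(y\otimes\,\cdot\,)\mbox{ is not injective}\}.
$$
The maps $A$ for which $D(A)$ has codimension at most $2$ form a set of
codimension at least $2m-2$.
\end{lemma}

\begin{proof}
For such an $A$, take a component $D_0$ of $D(A)$ of dimension at least
$b-2\ge3$. Choose a nonzero polynomial map $\varepsilon:D_0\to E$ with
$A(y\otimes\varepsilon(y))=0$. Let $E'$ be the span of its values, and put
$e':=\dim E'$. Let $l$ be the dimension of the span of the tensors
$y\otimes\varepsilon(y)$. It equals the dimension of the span of the products of
the coordinates of $y$ and of $\varepsilon$ in the domain $\C[D_0]$. By Hopf's
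lemma, a complex bilinear map $\C^i\times\C^j\to\C^l$ without zero divisors has
$l\ge i+j-1$. So $l\ge e'+2$.

Fix $e'$ and $l$. Consider the variety of all tuples
$(A,E',[y_j],[\varepsilon_j])_{1\le j\le l}$ such that $\varepsilon_j\in E'$ and
the tensors $y_j\otimes\varepsilon_j$ are independent and annihilated by $A$.
Its dimension is at most
$$
bem-lm+e'(e-e')+l(b+e'-2).
$$
Its fibre over a map $A$ as above has dimension at least $l(b-3)$, since the
$y_j$ may be any general points of $D_0$. Hence these maps have codimension at
least
$$
l(m-e'-1)-e'(e-e')\ \ge\ 2m-2+e'(m-e-3)\ \ge\ 2m-2 .
$$
This proves the lemma.
\end{proof}

\begin{proposition}\label{prop:bundle}
If $n\ge17$, the data of Proposition \ref{prop:seed} exist on $V$ with
${\rm rank}\,H=s-n+10$.
\end{proposition}

\begin{proof}
Since $\dim V=n$, there is a bundle $F$ of rank $n$ which is stably isomorphic to
$S^2T^*V\oplus TV$. We choose smooth homomorphisms
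$$
v:T^*V\to\R^6,\qquad A:\R^6\otimes T^*V\to F,\qquad B:\R^{10}\to F .
$$
The conditions ${\rm rank}\,v\le4$ and ${\rm rank}\,B\le8$ have codimensions
$2(n-4)$ and $2(n-8)$. At a point $x$ where neither holds, put
$$
Y:={\rm Im}\,v,\qquad K:={\rm Ker}\,v,\qquad E:=(F_x/{\rm Im}\,B)^* .
$$
Then $\dim Y\ge5$ and $\dim K\ge n-6\ge\dim E+3$. The map $A$ induces an
arbitrary element of ${\rm Hom}(Y\otimes E,K^*)$. Let $D\subset Y_\C$ be the
corresponding set in Lemma \ref{lem:pencil}. By that lemma, the condition
${\rm codim}\,D\le2$ has codimension at least $2n-14$. All three codimensions
exceed $n$. By transversality we may therefore assume that none of the three
conditions holds anywhere on $V$.

Define $Q:S^2T^*V\oplus\R^{10}\to F$ by
$$
Q(\zeta^2,z):=A(v\zeta\otimes\zeta)+Bz .
$$
Fix $x$. For $\varepsilon\in E$ let $\sigma_\varepsilon\in S^2T_xV$ be the quadric
$\zeta\mapsto\langle\varepsilon,A(v\zeta\otimes\zeta)\rangle$. For $k\in K$ we
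have $2\sigma_\varepsilon(\xi,k)=\langle\varepsilon,A(v\xi\otimes k)\rangle$.
Consequently
\begin{equation}\label{eq:nonsingular}
\sigma_\varepsilon\xi\ne0\qquad\mbox{for complex }\varepsilon\ne0
\mbox{ and }v\xi\notin D .
\end{equation}
In particular $Q$ is onto. So $H:={\rm Ker}\,Q$ is a bundle of rank $s-n+10$, and
$TV\oplus H$ is stably trivial. Let $\pi$ be its projection to $S^2T^*V$.

Let $\Gamma$ be the set of real $\zeta$ with $v\zeta\notin D$ at which all the
$\sigma_\varepsilon$ vanish. We claim that a quadric $\sigma$ which vanishes on
$\Gamma$ is one of the $\sigma_\varepsilon$. Split $T_x^*V=Y\oplus K$. For a
basis $\varepsilon_i$ of $E$ put
$$
l_i(y;t,k):=\langle\varepsilon_i,A(y\otimes(ty+k))\rangle ,
$$
so that $\sigma_{\varepsilon_i}$ takes the value $t\,l_i$ at $ty+k$. For
$y\notin D$ the $l_i$ are linear forms in $(t,k)$ which are independent even on
$t=0$. If $y$ is real, $\sigma(ty+k,ty+k)$ vanishes on their common kernel,
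because it does so where $t\ne0$. Hence it lies in the ideal they generate. By
Zariski density the same is true for every $y\in Y_\C\setminus D$.

Put $U:=(\C\oplus K_\C)^*$. On $Y_\C\setminus D$ the $l_i$ define an exact
sequence of algebraic vector bundles
$$
0\longrightarrow\wedge^2E_\C\longrightarrow E_\C\otimes U\longrightarrow S^2U .
$$
Since ${\rm codim}\,D\ge3$, the local cohomology of the structure sheaf with
support in $D$ vanishes in degrees at most $2$. Thus functions on
$Y_\C\setminus D$ are polynomials, and $H^1(Y_\C\setminus D,{\cal O})=0$.
Therefore
$$
\sigma(ty+k,ty+k)=\sum l_im_i ,
$$
where the $m_i$ are linear in $(t,k)$ and polynomial in $y$. The left side and
the $l_i$ are homogeneous of degree $2$ in $(y,k)$. So we may replace each $m_i$
by its part of degree $0$ in $(y,k)$, which is a constant multiple of $t$.
Setting $t=1$ proves the claim.

By the claim there are finitely many $\zeta_j\in\Gamma$ such that the kernel of
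$\sum\zeta_j^2\otimes\zeta_j^2$ is $\{\sigma_\varepsilon\}$. By
(\ref{eq:nonsingular}) the characteristic cone of this form lies in
$v^{-1}(D)$. So the form is regular. Choose $z_j$ with $Q(\zeta_j^2,z_j)=0$.
Again by (\ref{eq:nonsingular}), the map $(\zeta,z)\mapsto Q(\zeta^2,z)$ is a
submersion at these points. Hence they extend to smooth solutions near $x$. With
a cutoff function $\chi$ equal to $1$ near $x$, put $\omega_j:=\chi\zeta_j$ and
$h_j:=\chi^2(\zeta_j^2,z_j)$. Then $\sum\omega_j^2\otimes\omega_j^2$ is regular
in a neighborhood of $x$. Finitely many such neighborhoods cover $V$, and we
take all the corresponding sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Propositions \ref{prop:bundle} and \ref{prop:seed} give a regular smooth
isometric embedding in $\R^{s+12}$ when $n\ge17$. Example \ref{ex:parallel}
gives one in $\R^{s+3}$ when $V$ is parallelizable. By Theorem \ref{th:approx}
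each is a $C^\infty$ limit of analytic isometric immersions. Embeddings of a
closed manifold form a $C^1$ open set, so the theorem follows.
\end{proof}

\end{document}
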